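\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The isoperimetric problem and the systole]{The Isoperimetric Problem in Hyperbolic Manifolds and the Systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in every closed orientable hyperbolic $3$-manifold for volumes up to $ce^{c\sqrt{\ell}}$, where $\ell$ is the systole and $c>0$ is universal. The solutions are geodesic balls and tubes about shortest closed geodesics. The order $\sqrt\ell$ of the exponent is optimal in every commensurability class. In dimensions $n\geq4$ we show that geodesic balls remain the only solutions up to a volume exponential in $\ell$.
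\end{abstract}
\maketitle

\section{Introduction}

Given a Riemannian manifold $M$ and a volume $v$, the isoperimetric problem asks for the regions of volume $v$ with the least boundary area. This least area, as a function of $v$, is the isoperimetric profile $I_M(v)$. In the hyperbolic space $\HH^n$ the minimizers are the geodesic balls, and we write $I_n$ for the corresponding profile. In particular, every region of $\HH^n$ satisfies
\begin{equation}\label{yau}
|\partial\Omega|\geq (n-1)\,|\Omega|,
\end{equation}
and large balls show that the constant cannot be improved.

Much is known about other simply connected spaces of negative curvature. Yau \cite{Y} proved \eqref{yau} whenever the sectional curvature is at most $-1$, and Kleiner \cite{Kl} obtained the sharp comparison $I_M\geq I_3$ in dimension three. See \cite{CGW} for recent work on Cartan--Hadamard manifolds of higher dimension, and \cite{Ka} for symmetric spaces of rank one.

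The picture is far less complete in the presence of a fundamental group. Adams and Morgan \cite{AM} described the minimizers on hyperbolic surfaces. Ritor\'e and Ros \cite{RR} showed that stable tori in three dimensional space forms are flat. Among hyperbolic manifolds of infinite volume, Vargas Pallete and Viana treated the cyclic quotients of $\HH^3$ and the large minimizers of convex cocompact $3$-manifolds \cite{VV1}, and the validity of \eqref{yau} is studied in \cite{HMR} and \cite{VV2}.

This paper concerns closed hyperbolic manifolds. Such a manifold looks like $\HH^n$ at scales below its \emph{systole} $\ell$, the length of a shortest closed geodesic. It is natural to ask up to which volume its isoperimetric regions are the standard ones. By the work of Morgan and Johnson \cite{MJ}, they are geodesic balls below a threshold that depends on the manifold; see also \cite{NO}. That threshold tends to zero with $\ell$. When $\ell$ is large, the usual density estimates reach volumes of order $\ell$, whereas embedded balls exist up to volumes exponential in $\ell$.

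We find that in dimension three the answer lies strictly between these two scales.

\begin{theorem}\label{main}
There is a universal constant $c>0$ with the following property. Let $M$ be a closed orientable hyperbolic $3$-manifold with systole $\ell$, and let $0<v\leq ce^{c\sqrt{\ell}}$. Then every isoperimetric region of volume $v$ is a geodesic ball or a tube about a shortest closed geodesic, and
\begin{equation}\label{profile}
I_M(v)=\min\Big\{I_3(v),\ 2\sqrt{v^2+\pi\ell v}\Big\}.
\end{equation}
If $\ell$ exceeds a universal constant, only balls occur in this range.
\end{theorem}

Here balls and tubes are understood to be embedded. Both satisfy $|\partial\Omega|>2|\Omega|$, so the next result shows that the square root is optimal.

\begin{theorem}\label{sharp}
For every closed hyperbolic $3$-manifold there are a constant $C$, orientable finite covers $M_k$ with systoles $\ell_k\to\infty$, and regions $\Omega_k\subset M_k$ such that
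\[
|\Omega_k|\leq e^{C\sqrt{\ell_k}}\qquad\text{and}\qquad|\partial\Omega_k|<2|\Omega_k|.
\]
\end{theorem}

The main estimate behind Theorem \ref{main} uses only an upper curvature bound. It extends Yau's inequality beyond the simply connected case, in a range whose order is again optimal by Theorem \ref{sharp}.

\begin{theorem}\label{linear}
There is a universal constant $\ell_0$ such that, in every closed Riemannian $3$-manifold with sectional curvature at most $-1$ and systole $\ell\geq\ell_0$, all regions with $|\Omega|\leq e^{\sqrt\ell/5}$ satisfy $|\partial\Omega|\geq2|\Omega|$.
\end{theorem}

Let us outline the proof of Theorem \ref{main}. A minimizer of small volume is either a ball or has its boundary in the thin part of $M$, where known results on constant mean curvature surfaces apply. The substantial case is that of a minimizer $\Omega$ of large volume $e^T$. Comparison with a ball shows that its excess $|\partial\Omega|-2|\Omega|$ is $O(T)$. In $\HH^3$ the excess would control the deviation of the unit normal from any radial vector field, but $M$ has no globally defined radial field. We build a substitute by averaging the radial fields centered at the points of $\Omega$, and show that the error made in averaging can be absorbed when $T^2$ is small compared with $\ell$. On the other hand, a minimizer which is not a ball must cross a long sequence of concentric shells, and an average shell contributes a definite amount to the deviation. These two bounds are incompatible.

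The square root is particular to dimension three. In higher dimensions the first and second variation formulas force exponential growth, and we obtain a much longer range.

\begin{theorem}\label{higher}
For each $n\geq4$ there is $\ell(n)$ such that, in every closed hyperbolic $n$-manifold with systole $\ell\geq\ell(n)$, the isoperimetric regions of volume at most $e^{\ell/300}$ are geodesic balls.
\end{theorem}

\begin{remark}
The order of the exponent in Theorem \ref{higher} is also optimal, since $I_M(v)<I_n(v)$ once $v$ exceeds the volume of a ball of radius $\ell/2$; see Lemma \ref{upper}. We do not determine the best constants in the exponents, nor the minimizers beyond these ranges.
\end{remark}

\section{Preliminaries}

Unless stated otherwise, $M$ is a closed connected hyperbolic manifold of dimension $n\geq3$ and systole $\ell$. We set $d=n-1$ and $R=\ell/2$, so $R$ is the injectivity radius of $M$. Both volume and area are denoted by $|\cdot|$. The metric ball and sphere of radius $t$ about $x$ are $B_t(x)$ and $S_t(x)$, and $\rho_x$ is the distance from $x$. Except in Section \ref{examples}, the letters $c$ and $C$ stand for positive constants that depend only on $n$ and may change from line to line.

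\subsection{Isoperimetric regions}
A region is a set of finite perimeter. For every $V\in(0,|M|)$ there is an isoperimetric region $\Omega$ of volume $V$. We take $\Omega$ open, with $\Sigma=\partial\Omega$ equal to the support of its perimeter measure, and write $A=|\Sigma|$. Outside a closed set of dimension at most $n-8$, which is empty for $n\leq7$, the boundary is smooth with constant mean curvature \cite{Mo}. These facts hold in any closed Riemannian manifold.

We let $N$ be the outward unit normal and $h=\dv_\Sigma N$. Every Lipschitz vector field $Z$ on $M$ satisfies
\begin{equation}\label{first}
\int_\Sigma\dv_\Sigma Z=h\int_\Sigma Z\cdot N .
\end{equation}

We need the standard density estimate with a uniform constant.

\begin{lemma}\label{density}
Let $\Omega$ be an isoperimetric region in a closed $n$-manifold of nonpositive curvature and injectivity radius greater than $1$. Suppose that
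\begin{equation}\label{inward}
|\partial\Omega|\leq|\partial(\Omega\setminus B)|+\Lambda|\Omega\cap B|
\end{equation}
for all balls $B$ with $|\Omega\cap B|\leq\frac12$. Then there is $\theta=\theta(n,\Lambda)\in(0,1)$ such that
\begin{equation}\label{theta}
|\Omega\cap B_1(z)|\geq\theta\qquad\text{for every }z\in\overline\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Let $m(t)=|\Omega\cap B_t(z)|>0$. For almost every $t\leq 1$, the perimeters of $\Omega\cap B_t(z)$ and $\Omega\setminus B_t(z)$ add up to $|\partial\Omega|+2m'(t)$. The first set lifts to the universal cover, so its perimeter is at least $cm^{d/n}$ by \cite{Cr}. Thus $cm^{d/n}\leq2m'+\Lambda m$ while $m\leq\frac12$. It follows that $(m^{1/n})'\geq c$ as long as $m$ stays below a constant depending on $n$ and $\Lambda$. Integration gives \eqref{theta}.
\end{proof}

\subsection{Stability}
Let $\mathrm{II}$ be the second fundamental form of $\Sigma$. By the second variation formula \cite{BCE},
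\begin{equation}\label{stable}
\int_\Sigma|\nabla^\Sigma f|^2-(|\mathrm{II}|^2-d)f^2\geq0
\end{equation}
for every Lipschitz $f$ with mean zero and compact support in the regular part of $\Sigma$. A hypersurface of constant mean curvature with this property is called \emph{stable}.

\begin{lemma}\label{two}
Suppose that $|h|>d$. Of any two Lipschitz functions on $M$ with disjoint supports, at least one satisfies
\begin{equation}\label{onestable}
2(|h|-d)\int_\Sigma f^2\leq\int_\Sigma|\nabla^\Sigma f|^2 .
\end{equation}
In particular, $\Sigma$ is connected.
\end{lemma}

\begin{proof}
We have $|\mathrm{II}|^2-d\geq h^2/d-d\geq2(|h|-d)$. If both functions violate \eqref{onestable}, they still do so after being cut off near the singular set as in \cite{MR}. A nonzero linear combination with mean zero then contradicts \eqref{stable}. For the last assertion, use functions that are locally constant on $\Sigma$.
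\end{proof}

\subsection{Isoperimetric profile}
Let $\alpha(t)$ and $\omega(t)$ be the boundary area and the volume of a ball of radius $t$ in $\HH^n$. The ratio $\alpha/\omega$ is strictly decreasing. Define $r(v)$ by $\omega(r(v))=v$, so that $I_n(v)=\alpha(r(v))$. For $n=3$ we have $\alpha=4\pi\sinh^2t$ and $\omega=\pi(\sinh2t-2t)$, and therefore
\begin{equation}\label{excess}
0<I_3(v)-2v\leq4\pi r(v)\leq2\pi\log v\qquad\text{for large }v.
\end{equation}
In dimension three, a tube of radius $t$ about a closed geodesic of length $\lambda$ has volume $v=\pi\lambda\sinh^2t$ and boundary area
\begin{equation}\label{tube}
2v\coth t=2\sqrt{v^2+\pi\lambda v}.
\end{equation}
Balls and tubes give upper bounds for the profile even when they are not embedded; compare \cite{MJ}.

\begin{lemma}\label{upper}
For $0<v<|M|$ we have $I_M(v)\leq I_n(v)$, and the inequality is strict if $v>\omega(R)$. If $n=3$, then also $I_M(v)\leq2\sqrt{v^2+\pi\ell v}$.
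\end{lemma}

\begin{proof}
Fix $x$ on a shortest closed geodesic. Let $q(s)$ be the proportion of the geodesics issuing from $x$ that minimize up to time $s$. This function is nonincreasing, and $q(s)<1$ for $s>R$. Choose $t$ with $|B_t(x)|=v$. Then $v=\int_0^t q\alpha\geq q(t)\omega(t)$ and $t\geq r(v)$, so
\[
|\partial B_t(x)|\leq q(t)\alpha(t)\leq v\,\frac{\alpha(t)}{\omega(t)}\leq I_n(v).
\]
If $v>\omega(R)$, then $t>r(v)$ and the last inequality is strict. The same argument applies to the metric neighborhoods of the geodesic, because the model ratio $2\coth t$ is also decreasing.
\end{proof}

\begin{lemma}\label{curv}
If $V<|M|/2$, then $|h|\leq d\coth r(V)$. If in addition $V\geq1$ and $R>1$, then \eqref{theta} holds with $\theta=\theta(n)$.
\end{lemma}

\begin{proof}
Suppose that $|h|=d\coth t>d$. Apply Theorem \ref{HK} to $\Omega$ or to its complement, according to the sign of $h$. Both have volume at least $V$, so Lemma \ref{upper} gives
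\[
\frac{\omega(t)}{\alpha(t)}\geq\frac VA\geq\frac{\omega(r(V))}{\alpha(r(V))}.
\]
Hence $t\geq r(V)$, which is the first assertion.

The profile is continuous, and its upper right derivative at $v$ is at most the mean curvature of a minimizer of volume $v$ \cite{BP,MJ}. Therefore $I_M(V)\leq I_M(V-m)+\Lambda m$ for $V\geq 1$ and $0\leq m\leq\frac12$, with $\Lambda=d\coth r(\frac12)$. This implies \eqref{inward}.
\end{proof}

\section{The isoperimetric problem in hyperbolic manifolds}

\subsection{Some properties of the minimizers}
In this subsection $\Omega$ is an isoperimetric region of volume $V<|M|/2$. We first show that $\Omega$ is a ball as soon as some piece of it is isolated inside an embedded ball.

\begin{lemma}\label{sep}
If $t<\inj(x)$ and $\Sigma$ meets $B_t(x)$ but not $S_t(x)$, then $\Omega$ is a geodesic ball.
\end{lemma}

\begin{proof}
The sphere $S_t(x)$ lies in one of the sets $\Omega$ and $M\setminus\overline\Omega$. Let $F$ be the intersection of the other one with $B_t(x)$. It has positive volume and compact closure in $B_t(x)$, so we may replace it by a ball of the same volume centered at $x$. By minimality and the isoperimetric theorem in $\HH^n$, the set $F$ is a ball. Thus $|h|>d$, and $\Sigma=\partial F$ by Lemma \ref{two}. If $\Omega$ were the complement of $\overline F$, we would have $A=I_n(|M|-V)>I_n(V)$, contrary to Lemma \ref{upper}.
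\end{proof}

\begin{lemma}\label{diam}
If $\Omega$ is not a geodesic ball, then every $x\in\Sigma$ satisfies
\[
\inj(x)\leq C\tanh r(V)\,\cosh^d r(V).
\]
\end{lemma}

\begin{proof}
Let $\tau=\tanh r(V)$, so that $|h|\tau\leq d$. By Lemma \ref{sep}, $\Sigma$ meets $S_t(x)$ for every $t<\inj(x)$. Hence $B_{\inj(x)}(x)$ contains at least $\inj(x)/2\tau-1$ disjoint balls of radius $\tau$ centered on $\Sigma$. Each carries area at least $c\tau^d$ by Proposition \ref{mono}, while $A\leq C\sinh^dr(V)$.
\end{proof}

Now fix $y\in\overline\Omega$ and write
\[
\rho=\rho_y,\qquad\nu=N\cdot\nabla\rho,\qquad u(t)=|\Omega\cap S_t(y)|.
\]
Note that $|\nabla^\Sigma\rho|^2=1-\nu^2$ on $\Sigma\cap B_R(y)$. If $V\geq1$, then $A\leq CV$, and for almost every $t<R$ the divergence theorem gives
\begin{equation}\label{ubound}
u(t)=\int_{\Omega\cap B_t(y)}d\coth\rho-\int_{\Sigma\cap B_t(y)}\nu\leq CV .
\end{equation}

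\begin{lemma}\label{shell}
Suppose that $V\geq1$ and that $\Omega$ is not a geodesic ball. Let $U=\{t<\rho\leq t+2\}$, where $\log V+C\leq t<R-2$, and let $u^*$ be the essential supremum of $u$ on $[t,t+2]$. Then $|\Omega\cap U|\geq\theta$ and
\begin{equation}\label{shellineq}
|\Omega\cap U|^2\leq C\,(u^*)^{2/d}\,|\Sigma\cap U|\int_{\Sigma\cap U}(1-\nu^2).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{sep}, the sphere $S_{t+1}(y)$ contains a point of $\overline\Omega$. The first assertion follows from \eqref{theta} at this point.

By \eqref{ubound} and the lower bound on $t$, the region $\Omega$ occupies at most half of $S_s(y)$ for almost every $s\in[t,t+2]$. The isoperimetric inequality on a round sphere shows that this slice has perimeter at least $c\,u(s)^{1-1/d}\geq c\,u(s)(u^*)^{-1/d}$. By the coarea formula,
\[
\int_{\Sigma\cap U}|\nabla^\Sigma\rho|\geq c\,(u^*)^{-1/d}\,|\Omega\cap U| .
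\]
The Cauchy--Schwarz inequality gives \eqref{shellineq}.
\end{proof}

\subsection{An averaged radial field}
For a region in a simply connected $3$-manifold of curvature at most $-1$, the divergence theorem expresses the excess as a sum of nonnegative terms:
\[
|\partial\Omega|-2|\Omega|=\int_{\partial\Omega}(1-N\cdot\nabla\rho_y)+\int_\Omega(\Delta\rho_y-2).
\]
This is the argument of \cite{Y}. The next proposition is a substitute for this identity in a closed manifold. The vector field in its proof is a truncated version of the exponentially weighted averages used by Sullivan \cite{Su} and by Besson, Courtois and Gallot \cite{BCG}. Here the average is taken over the region itself.

\begin{proposition}\label{key}
Let $M$ be a closed $3$-manifold with sectional curvature at most $-1$ and injectivity radius $R$. Let $\Omega$ be a nonempty smooth region of volume $V$ satisfying \eqref{theta}, with boundary $\Sigma$ of area $A$. Suppose that
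\[
T\geq\max\{2,\log(6/\theta)\},\qquad V\leq e^T,\qquad R\geq12T^2,
\]
and set $\delta=3T/R$. Then there is $y\in\Omega$ for which
\[
D_y:=\int_{\Sigma\cap B_{1/\delta}(y)}(1-N\cdot\nabla\rho_y)+\int_{\Omega\cap B_{1/\delta}(y)}(\Delta\rho_y-2)
\]
satisfies $D_y\leq6(A-2V)+24\delta$.
\end{proposition}

\begin{proof}
Observe that $\delta T\leq\frac14$ and $1<1/\delta<R$. The weight
\[
w(t)=(e^{-\delta t}-e^{-3T})_+
\]
vanishes for $t\geq R$ and lies in $[\frac13,1]$ for $t\leq1/\delta$. Put $\varphi(x)=\int_\Omega w(\rho_y(x))\,dy$. By \eqref{theta},
\begin{equation}\label{phi}
\theta/3\leq\varphi\leq V\qquad\text{on }\overline\Omega .
\end{equation}
For a quantity $F_y(x)$ depending on $y\in\Omega$, define its average by
\[
\langle F\rangle(x)=\frac1{\varphi(x)}\int_\Omega w(\rho_y(x))\,F_y(x)\,dy .
\]
In a neighborhood of $\overline\Omega$ we set
\[
X=\langle\nabla\rho\rangle,\qquad\psi=1-|X|^2=\big\langle|\nabla\rho-X|^2\big\rangle,\qquad\beta=\langle\Delta\rho-2\rangle\geq0,
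\]
and we let
\[
D=\int_\Sigma(1-X\cdot N)+\int_\Omega\beta .
\]
Since $1-X\cdot N=\langle1-N\cdot\nabla\rho\rangle$, Fubini's theorem and \eqref{phi} give $D\geq\frac1{3V}\int_\Omega D_y\,dy$. It is therefore enough to prove that
\begin{equation}\label{goal}
D\leq2(A-2V)+8\delta .
\end{equation}

The singularity of $\nabla^2\rho_y$ at $y$ is integrable, so $X$ is Lipschitz and can be differentiated under the integral sign. As $w'=-\delta w-\delta e^{-3T}$ on $(0,R)$, we find
\begin{equation}\label{dX}
\nabla X=\langle\nabla^2\rho\rangle-\delta Q+E,
\end{equation}
where $Q=\langle(\nabla\rho-X)\otimes(\nabla\rho-X)\rangle$ and
\[
E(x)=-\frac{\delta e^{-3T}}{\varphi(x)}\int_{\Omega\cap B_R(x)}(\nabla\rho_y-X)\otimes\nabla\rho_y\,dy .
\]
The tensor $Q$ is nonnegative and has trace $\psi$. On $\overline\Omega$, the operator norm of $E$ and $|\tr E|$ are at most $6\delta e^{-3T}V/\theta\leq\delta e^{-T}$. Taking the trace in \eqref{dX} gives
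\begin{equation}\label{divX}
\dv X\geq2+\beta-\delta\psi-\delta e^{-T},
\end{equation}
and integration over $\Omega$ yields
\begin{equation}\label{almost}
A-2V\geq D-\delta\int_\Omega\psi-\delta .
\end{equation}

\begin{claim}
We have $\int_\Omega\psi\leq2TD+3$.
\end{claim}

Since $2\delta T\leq\frac12$, the claim and \eqref{almost} imply \eqref{goal}.

To prove the claim, we differentiate $\psi$ along $X$. By Hessian comparison, the tensor $\nabla^2\rho-(\mathrm{Id}-\nabla\rho\otimes\nabla\rho)$ is nonnegative, and its trace is $\Delta\rho-2$. As $|X|\leq1$,
\[
\nabla^2\rho(X,X)\leq|X|^2-(X\cdot\nabla\rho)^2+\Delta\rho-2\leq|\nabla\rho-X|^2+\Delta\rho-2 .
\]
Averaging and using \eqref{dX}, we obtain
\begin{equation}\label{Xpsi}
X\cdot\nabla\psi=-2\,\nabla_XX\cdot X\geq-2\psi-2\beta-2\delta e^{-T}.
\end{equation}
Now consider the $C^1$ function
\[
G(s)=\int_0^s\min\{T,\log(1/\sigma)\}\,d\sigma,\qquad0\leq s\leq1 .
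\]
It satisfies $0\leq G'\leq T$, $0\leq G(s)\leq Ts$ and $G(s)-sG'(s)=(s-e^{-T})_+$. By \eqref{divX} and \eqref{Xpsi},
\begin{align*}
\dv\big(G(\psi)X\big)&\geq2\big(G(\psi)-\psi G'(\psi)\big)-\delta T\psi-2T\beta-3\delta Te^{-T}\\
&\geq\psi-2T\beta-3e^{-T}.
\end{align*}
On $\Sigma$ we have
\[
G(\psi)\,X\cdot N\leq T\psi\leq2T(1-|X|)\leq2T(1-X\cdot N).
\]
The claim follows from the divergence theorem and $V\leq e^T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $T=\sqrt\ell/5$. The injectivity radius is $R=\ell/2\geq12T^2$, and $|M|\geq\omega(R)>e^T$ for large $\ell$. Minimize $|\partial\Omega|-2|\Omega|$ among all regions of volume at most $e^T$, and suppose that the minimum is negative.

A minimizer $\Omega$ is then nonempty and isoperimetric, hence smooth. It satisfies \eqref{inward} with $\Lambda=2$, so \eqref{theta} holds with a universal $\theta$. For large $\ell$, Proposition \ref{key} gives $y\in\Omega$ with $D_y\leq24\delta\leq6/T$. On the other hand,
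\[
D_y\geq\int_{\Omega\cap B_1(y)}(\Delta\rho_y-2)\geq2(\coth1-1)\,\theta .
\]
This is impossible when $\ell$ is large.
\end{proof}

\subsection{Balls and tubes}

\begin{proof}[Proof of Theorem \ref{main}]
We will find universal constants $v_0,c_1,\ell_1>0$ and classify the isoperimetric regions $\Omega$ of volume $V$ in the following two cases:
\[
\text{I. }\ V\leq v_0;\qquad\qquad\text{II. }\ \ell\geq\ell_1\ \text{ and }\ V\leq e^{c_1\sqrt\ell}.
\]
They cover the range in the theorem if $c\leq\min\{1,c_1\}$ and $ce^{c\sqrt{\ell_1}}\leq v_0$. It suffices to show that $\Omega$ is a ball or a tube about some closed geodesic, and that it is a ball in Case II. Indeed, \eqref{tube} and Lemma \ref{upper} then force the core of a minimizing tube to have length $\ell$, and they give \eqref{profile}.

\medskip
\noindent\emph{Case I: small volume.}
By the Margulis lemma there is a universal $\mu>0$ such that the thin part $\{\inj<\mu\}$ of $M$ is a disjoint union of open tubes about closed geodesics. In particular, $|M|\geq\omega(\mu)$. Choose $v_0$ so small that $I_3(v_0)<\omega(\mu)$ and that the bound of Lemma \ref{diam} is less than $\mu$ for $V\leq v_0$. Note that $2v_0<I_3(v_0)<|M|$.

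Suppose that $\Omega$ is not a ball. Then $\Sigma$ lies in the thin part. Let $\Sigma_0$ be a component of $\Sigma$ and let $\widetilde\Sigma$ be a component of its preimage in $\HH^3$. This is a properly embedded surface of constant mean curvature which stays within a bounded distance of a geodesic $\gamma$, a lift of the core of the tube containing $\Sigma_0$.

If $\widetilde\Sigma$ were compact, it would be a round sphere by Theorem \ref{hsiang}. Its translates under the deck group would bound disjoint closed balls. Since $|h|>2$, we would have $\Sigma=\Sigma_0$, and $\Omega$ would be a ball by Lemma \ref{sep}.

Hence $\widetilde\Sigma$ is noncompact. By Theorem \ref{hsiang} it is a surface of revolution about $\gamma$, and it is periodic along $\gamma$. Thus $\Sigma_0$ is a torus. If $t$ is the largest distance from $\gamma$ on $\widetilde\Sigma$, comparison with the tube of radius $t$ gives $|h|\geq\tanh t+\coth t>2$. By Lemma \ref{two} we have $\Sigma=\Sigma_0$, and this stable torus is flat by Theorem \ref{flat}.

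On a flat surface of revolution, the length of the parallels is an affine function of arclength along a meridian. Here it is bounded, hence constant. So $\Sigma$ bounds a tube, whose volume is less than $A/2\leq I_3(v_0)/2<|M|/2$. This tube must be $\Omega$.

\medskip
\noindent\emph{Case II: large systole.}
Let $K\geq60$ be a universal constant, to be fixed at the end, and let $c_1=(2K)^{-1/2}$. As $|M|\geq\omega(R)$, we have $V<|M|/2$ when $\ell_1$ is large. Suppose that $\Omega$ is not a ball. By Lemma \ref{diam}, the number $T=\log V$ is then as large as we wish, provided $\ell_1$ is large. By assumption, $R\geq KT^2$.

Lemma \ref{upper} and \eqref{excess} give $A-2V\leq2\pi T$. By Lemma \ref{curv} and Proposition \ref{key}, there is $y\in\Omega$ such that
\begin{equation}\label{small}
\int_{\Sigma\cap B_{KT/3}(y)}(1-\nu)\leq D_y\leq40\,T .
\end{equation}
Here we used $1/\delta\geq KT/3$.

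Let $J=\lceil KT/10\rceil$. For $0\leq j\leq J$ define
\[
U_j=\{2T+2j<\rho\leq2T+2j+2\},
\]
\[
m_j=|\Omega\cap U_j|,\qquad e_j=\int_{\Sigma\cap U_j}(1-\nu).
\]
These shells lie in $B_{KT/3}(y)$, and Lemma \ref{shell} applies to each of them. In particular, $\theta\leq m_j\leq V$. Let $u_j^*$ be the corresponding essential supremum of $u$, and set $\sigma_j=e_{j-1}+e_j$ for $j\geq1$.

The field $\nabla\rho/\sinh^2\rho$ is divergence free in $B_R(y)\setminus\{y\}$. Hence, for almost all $t'<t<R$,
\[
\frac{u(t)}{\sinh^2t}+\int_{\Sigma\cap\{t'<\rho<t\}}\frac1{\sinh^2\rho}
=\frac{u(t')}{\sinh^2t'}+\int_{\Sigma\cap\{t'<\rho<t\}}\frac{1-\nu}{\sinh^2\rho}.
\]
The function $\sinh^2\rho$ varies by a bounded factor on $U_{j-1}\cup U_j$. Averaging over the radii $t'$ of $U_{j-1}$, we get
\[
u_j^*+|\Sigma\cap U_j|\leq C(m_{j-1}+\sigma_j)\leq Cm_{j-1}(1+\sigma_j).
\]
Insert this in \eqref{shellineq}, with $d=2$ and $1-\nu^2\leq2(1-\nu)$. The result is
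\[
m_j^2\leq C\,m_{j-1}^2\,(1+\sigma_j)^2\sigma_j,\qquad1\leq j\leq J .
\]
Let $\bar\sigma$ be the arithmetic mean of $\sigma_1,\dots,\sigma_J$. We multiply the inequalities above and compare geometric and arithmetic means. Since $J\geq T=\log V$,
\[
C(1+\bar\sigma)^2\bar\sigma\geq\Big(\frac{m_J}{m_0}\Big)^{2/J}\geq\Big(\frac\theta V\Big)^{2/J}\geq\theta^2e^{-2}.
\]
Thus $\bar\sigma\geq c_2$, where $c_2>0$ is universal and does not depend on $K$. By \eqref{small},
\[
40\,T\geq\sum_{j=0}^Je_j\geq\frac{J\bar\sigma}2\geq\frac{c_2KT}{20}.
\]
This is false once $K>800/c_2$. So $\Omega$ is a ball, and the theorem is proved.
\end{proof}

\subsection{Optimality of the square root}\label{examples}
It is known that \eqref{yau} fails in nonelementary convex cocompact hyperbolic $3$-manifolds; see \cite{HMR,VV2}. We estimate the volume at which it fails for a Schottky group whose generators have length of order $k$. A cover of degree $e^{O(k)}$ then raises the systole to order $k^2$.

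\begin{proof}[Proof of Theorem \ref{sharp}]
After passing to a finite cover, write the manifold as $\HH^3/\Gamma$ with $\Gamma$ as in Theorem \ref{groups}. Fix $o\in\HH^3$ and nontrivial elements $a,b\in\Gamma$ with no common fixed point at infinity. In this proof the constants may depend on these choices, but not on $k$.

\medskip
\noindent\emph{Step 1: a Schottky manifold.}
As $k\to\infty$, the four points $a^{\pm k}o$, $b^{\pm k}o$ converge to distinct points at infinity. Their Gromov products at $o$ are therefore bounded, while their distances from $o$ lie between $ck$ and $Ck$. Consequently, for large $k$, the broken geodesics spelled by reduced words in $a^k,b^k$ are quasigeodesics with constants independent of $k$.

It follows that $F_k=\langle a^k,b^k\rangle$ is free and convex cocompact, and that an element of cyclically reduced length $m$ has translation length at least $ckm$. Moreover, the convex core of $\HH^3/F_k$ lies within distance $C$ of a wedge of two loops of length at most $Ck$.

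Let $W_t$ be the closed $(1+t)$-neighborhood of the convex core, for $t\geq0$. Then $|W_1|\leq Ck$. The surface $\partial W_0$ is convex, of class $C^{1,1}$, and has Euler characteristic $-2$. Let $A_0$ be its area, $\kappa_1,\kappa_2\geq0$ its principal curvatures, and $H_0=\int(\kappa_1+\kappa_2)$. The Gauss--Bonnet theorem gives $\int\kappa_1\kappa_2=A_0-4\pi$. Hence
\begin{align*}
|\partial W_t|&=\int_{\partial W_0}(\cosh t+\kappa_1\sinh t)(\cosh t+\kappa_2\sinh t)\\
&=A_0\cosh2t+\tfrac12H_0\sinh2t-4\pi\sinh^2t .
\end{align*}
The first line shows that $A_0+\frac12H_0\leq|W_1|\leq Ck$. The second gives
\[
\frac d{dt}\big(|\partial W_t|-2|W_t|\big)=(H_0-2A_0+4\pi)e^{-2t}-4\pi .
\]
Therefore $|\partial W_t|-2|W_t|\leq Ck-4\pi t$. For a suitable $t\leq Ck$, the region $W=W_t$ satisfies
\begin{equation}\label{W}
|\partial W|<2|W|\qquad\text{and}\qquad|W|\leq e^{Ck}.
\end{equation}

\medskip
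\noindent\emph{Step 2: raising the systole.}
We use the construction of graphs of large girth due to Margulis \cite{Ma}. Identify $F_k$ with the free group generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$,
and let $H$ be the kernel of reduction modulo $4^k$. Its index is at most $4^{4k}$. A word of length at most $k$ has entries bounded by $3^k$, so it lies in $H$ only if it is trivial. As $H$ is normal, all its nontrivial elements have translation length at least $\lambda=ck^2$. The preimage $W'$ of $W$ in $\HH^3/H$ still satisfies \eqref{W}, with a larger $C$.

\medskip
\noindent\emph{Step 3: a closed cover.}
The argument of this step is a standard use of retractions; compare \cite{RZ}. By Theorem \ref{groups} there are a finite index subgroup $\Gamma_1\subset\Gamma$ containing $H$ and a retraction $p:\Gamma_1\to H$. Choose a compact set $Y\subset\HH^3$ such that $HY$ is the preimage of $W'$. Let $\mathcal A$ be the set of $g\in\Gamma_1\setminus H$ with $gY\cap Y\neq\emptyset$. Let $\mathcal B$ be a set of representatives of the nontrivial conjugacy classes of $\Gamma_1$ with translation length less than $\lambda$. Both sets are finite.

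If $g\in\mathcal A$, then $g\neq p(g)$. If $g\in\mathcal B$, then $g$ is not conjugate to $p(g)$, by Step 2. By conjugacy separability, these statements remain true modulo some normal subgroup $\Gamma_2$ of finite index in $\Gamma_1$. Replacing $\Gamma_2$ by $\Gamma_2\cap p^{-1}(\Gamma_2)$, we may assume that $p(\Gamma_2)\subset\Gamma_2$.

Every $g\in H\Gamma_2$ now satisfies $p(g)\equiv g$ modulo $\Gamma_2$. Hence $H\Gamma_2$ contains no element of $\mathcal A$ and no $\Gamma_1$-conjugate of an element of $\mathcal B$. The first fact shows that $W'$ projects injectively onto a region $\Omega_k$ of the closed manifold $M_k=\HH^3/H\Gamma_2$. The second shows that the systole of $M_k$ satisfies $\ell_k\geq ck^2$. The theorem follows from \eqref{W}.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{higher}]
Here $d\geq3$. Let $\ell$ be large, and suppose that $\Omega$ is an isoperimetric region of volume $V\leq e^{\ell/300}$ which is not a ball. Then $V<|M|/2$, and $V\geq1$ by Lemma \ref{diam}. Fix $y\in\Sigma$ and set
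\[
s=1-\nu^2,\qquad\eta=(|h|-d)_+,\qquad\varepsilon=e^{-R/100}.
\]
For $t_*\in\{R/2,\,3R/4\}$ consider the function
\[
f(\rho)=\big(e^{-|\rho-t_*|/10}-\varepsilon\big)_+ .
\]
The two choices have disjoint supports in $B_R(y)$. Hence one of them satisfies
\begin{equation}\label{eta}
\eta\int_\Sigma f^2\leq\frac12\int_\Sigma(f')^2s .
\end{equation}
This is Lemma \ref{two} if $\eta>0$, and it is trivial if $\eta=0$. We fix that choice.

Apply \eqref{first} to $Z=f^2\nabla\rho$. We have
\[
\dv_\Sigma Z=2ff's+f^2(d-s)\coth\rho\geq2ff's+f^2(d-s)
\]
and
\[
h\nu\leq d\sqrt{1-s}+\eta\leq d-\tfrac d2s+\eta .
\]
Together with \eqref{eta}, these give
\begin{equation}\label{growth}
\Big(\frac d2-1\Big)\int_\Sigma f^2s\leq\int_\Sigma\Big(2|ff'|+\frac12(f')^2\Big)s .
\end{equation}
The coefficient on the left is at least $\frac12$. Using $2|ff'|\leq\frac14f^2+4(f')^2$ and $(f')^2\leq\frac1{50}(f^2+\varepsilon^2)$, we obtain
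\[
\int_\Sigma f^2s\leq18\int_\Sigma(f')^2s\leq\frac{9}{25}\int_\Sigma(f^2+\varepsilon^2)s .
\]
Therefore $\int_\Sigma f^2s\leq\varepsilon^2A$.

On the shell $U=\{t_*-1<\rho\leq t_*+1\}$ we have $f\geq\frac12$, so $\int_{\Sigma\cap U}s\leq4\varepsilon^2A$. Lemma \ref{shell}, inequality \eqref{ubound} and $A\leq CV$ now give
\[
\theta^2\leq CV^{2+2/d}\varepsilon^2\leq CV^{8/3}e^{-\ell/100}\leq Ce^{-\ell/900}.
\]
This is a contradiction for large $\ell$.
\end{proof}

\begin{remark}
The coefficient $\frac d2-1$ in \eqref{growth} vanishes exactly when $n=3$. Theorem \ref{sharp} shows that the exponential range itself is lost in that dimension.
\end{remark}

\section{Appendix}

We state here the results from the literature on which the proofs depend. In the first two, $\Omega$ is an isoperimetric region of a closed hyperbolic $n$-manifold, with boundary $\Sigma$ and mean curvature $h$.

\begin{proposition}[Monotonicity]\label{mono}
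If $z\in\Sigma$, $\tau\leq\min\{1,\inj(z)\}$ and $|h|\tau\leq d$, then $|\Sigma\cap B_\tau(z)|\geq c(n)\,\tau^d$.
\end{proposition}
\begin{proof}
This is the monotonicity formula for varifolds of bounded mean curvature; see \cite[\S17]{Si}.
\end{proof}

\begin{theorem}[Heintze--Karcher]\label{HK}
If $h=d\coth t$ with $t>0$, then
\[
|\Omega|\leq|\Sigma|\int_0^t(\cosh s-\coth t\,\sinh s)^d\,ds=|\Sigma|\,\frac{\omega(t)}{\alpha(t)} .
\]
\end{theorem}
\begin{proof}
See \cite{HK}. Singularities cause no difficulty, because the points of $\Sigma$ nearest to a point of $\Omega$ are regular \cite[Appendix C]{Gr}.
\end{proof}

\begin{theorem}[Alexandrov, Hsiang]\label{hsiang}
Let $\widetilde\Sigma\subset\HH^3$ be a connected, properly embedded surface of constant mean curvature without boundary. If it is compact, it is a round sphere. If it is noncompact and lies within a bounded distance of a geodesic, it is invariant under the rotations about that geodesic.
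\end{theorem}
\begin{proof}
See \cite{Hs} and \cite{LR}.
\end{proof}

\begin{theorem}[Ritor\'e--Ros]\label{flat}
A stable torus of constant mean curvature in an orientable $3$-manifold of constant sectional curvature is flat.
\end{theorem}
\begin{proof}
See \cite{RR}.
\end{proof}

\begin{theorem}[Agol, Haglund--Wise, Hamilton--Wilton--Zalesskii]\label{groups}
Every closed hyperbolic $3$-manifold has an orientable finite cover $\HH^3/\Gamma$ with the following properties.
\begin{enumerate}
\item Every convex cocompact subgroup of $\Gamma$ is a retract of a finite index subgroup of $\Gamma$.
\item Every finite index subgroup of $\Gamma$ is conjugacy separable: two elements that are not conjugate remain so in some finite quotient.
\end{enumerate}
\end{theorem}
\begin{proof}
By \cite{Ag}, we can take $\Gamma$ to be the fundamental group of a compact special cube complex. Convex cocompact subgroups are quasiconvex, so (1) follows from \cite{HW}; see also \cite{CDW}. For (2), see \cite{HWZ}.
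\end{proof}

\end{document}
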